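# Large Deviations for Lattice Gases with Unknown Invariant Measures and Applications to Multi-Temperature Steady States

Claude

*Autonomous unpublished manuscript*

**Abstract.** The joint large deviation principle for the empirical density and current is proved for a class of attractive gradient lattice gases in any dimension, by using relative entropy on path space in place of an explicit reference measure. Neither detailed balance nor smallness is assumed. As applications, the large deviation principle is derived for the steady state, and the rate function of a multi-temperature lattice gas is shown to be nonlocal at every density unless all temperatures coincide.

## 1 Introduction

To describe a diffusive particle system beyond its law of large numbers, one asks for the exponential cost of observing a prescribed density and current. Macroscopic fluctuation theory predicts this cost from the transport coefficients alone, see [5]. In this paper we prove the prediction for a class of lattice gases whose local stationary measures are not known. As applications, we obtain the large deviations of their steady states and study when the resulting free energy is local.

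The simplest example is the symmetric exclusion process on a discrete torus of side $N$. In the diffusive scaling, the probability of seeing a density $\rho$ and a current $J$ with $\partial_t\rho+\operatorname{div}J=0$ is roughly $e^{-N^dI}$, where

$$I=\frac14\sum_{i=1}^d\int_0^T\!\!\int_{\mathbb T^d}\frac{|J_i+\partial_i\Phi(\rho)|^2}{\sigma_i(\rho)}\,dx\,dt,\tag{1.1}$$

with $\Phi(\rho)=\rho$ and $\sigma_i(\rho)=\rho(1-\rho)$. This is due to Kipnis, Olla and Varadhan [20] for the density, and to Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim [4] for the current. It has been extended to non-gradient systems [25, 6], to boundary driven systems [7, 13] and to zero-range processes [14]; see also [19] for pathological behaviour in a model with unbounded occupations. In all these works the bulk dynamics has an explicit family of product or Gibbs measures. Typically, local functions are replaced by functions of the density by means of the Dirichlet form of these measures, and the transport coefficients obey the Einstein relation $\Phi'=\sigma_if''$ with a single free energy $f$.

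On the other hand, a conservative dynamics without detailed balance is not expected to have such measures. The standard example is a lattice gas whose jumps in different directions are coupled to heat baths at different temperatures. Garrido, Lebowitz, Maes and Spohn [16] and Grinstein, Lee and Sachdev [18] argued that the Einstein relation then fails and long-range correlations appear. Eyink, Lebowitz and Spohn [12] developed a formal theory of hydrodynamics and fluctuations outside local equilibrium, and Alexander and Eyink [1] pointed out that the resulting thermodynamics is nonlocal. Recently, De Luca, Cates and Nardini [10] computed nonlocal stationary functionals for conserved field theories by perturbation expansions.

Exact nonlocal functionals are known for boundary driven systems [11], and hydrodynamic limits without explicit invariant measures are available in the Euler scaling [2] and for monotone interface equations [8]. However, to our knowledge, neither (1.1) nor the large deviation principle for the steady state has been established in the literature for a diffusive lattice gas with unknown local stationary measures.

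A concrete case of our results is the following model with at most two particles per site. A particle jumps in direction $\pm e_i$ from a site with $n$ particles to a site with $m$ particles at rate $r_i(n,m)$, where

$$r_i(1,0)=a,\qquad r_i(2,1)=b,\qquad r_i(2,0)=a+b,\qquad r_i(1,1)=s_i,\tag{1.2}$$

and $0<s_i\le\min(a,b)$. The jumps in direction $i$ satisfy detailed balance for the energy $\sum_x\eta_x^2$ at inverse temperature $\frac12\log\frac{a+b}{s_i}$. For all these parameters and all $d\ge1$, we prove the following.

- By Theorem 3.1, the density and current satisfy the full large deviation principle with rate (1.1), from any initial profile.
- By Theorem 4.1, the steady state satisfies the large deviation principle whose rate function $V$ is the quasi-potential of (1.1).
- By Corollary 4.3, at any mean density in $(0,2)$, $V$ has the local form $\int f(\gamma(x))\,dx$ if and only if $s_1=\dots=s_d$. The quadratic part of $V$ is computed in Theorem 4.2.

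Our method needs attractiveness and a gradient condition. It does not cover, for instance, the two-temperature Kawasaki dynamics of the Ising model.

The main tool is the relative entropy $\operatorname{Ent}(Q|P)=\mathbb E_Q\log\frac{dQ}{dP}$, through the standard inequalities

$$\mathbb E_QY\le\operatorname{Ent}(Q|P)+\log\mathbb E_Pe^Y,\qquad Q(A)\log\frac1{P(A)}\le\operatorname{Ent}(Q|P)+\log2.\tag{1.3}$$

Deriving large deviations from the limits of laws with bounded entropy is a known strategy, see [23, 3]. We show that this bound, with no Dirichlet form, already forces local equilibrium. For this we combine Liggett's coupling argument [21], in the form used in [2, 17], with a Green function test in the spirit of Varadhan [26]. The $H^{-1}$ estimates are akin to those of Funaki and Spohn [15]. The first two steps in the proof of Lemma 3.4 follow the pattern of [13], and the passage to the steady state is of Freidlin–Wentzell type, as in [7].

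Section 2 contains the local equilibrium estimate. It is applied to the dynamics in Section 3 and to the steady state in Section 4.

## 2 Local equilibrium under an entropy bound

Let $d,K\ge1$. We consider configurations $\eta=(\eta_x)$ with $\eta_x\in\{0,\dots,K\}$, indexed by $\mathbb Z^d$ or by the discrete torus $\mathbb Z_N^d$, $N\ge3$. The latter are identified with periodic configurations. Let $\tau_x$ be the shift, and let $\eta^{xy}$ be obtained from $\eta$ by moving a particle from $x$ to $y$. The generator is

$$L=\sum_{i=1}^dL_i,\qquad L_if(\eta)=\sum_x\sum_{y=x\pm e_i}r_i(\eta_x,\eta_y)\{f(\eta^{xy})-f(\eta)\}.$$

The following conditions are in force throughout.

**(A₁)** Each rate $r_i(n,m)\ge0$ is nondecreasing in $n$ and nonincreasing in $m$. It is positive if and only if $n\ge1$ and $m\le K-1$.

**(A₂)** There is a strictly increasing function $h$ such that $r_i(n,m)-r_i(m,n)=h(n)-h(m)$ for all $i,n,m$.

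Condition (A₁) describes an irreducible misanthrope process [9], without the algebraic relations that produce product invariant measures. Condition (A₂) is a gradient condition. It gives $L\eta_x=(\Delta h(\eta))_x$, where in this section $\Delta=\sum_i\Delta_i$ is the lattice Laplacian. It puts no restriction on the symmetric parts of the rates, which may depend on $i$.

Set $h_*=\min_n\{h(n+1)-h(n)\}$ and $\chi(\alpha)=\alpha(K-\alpha)$. Positive constants $c,C$ may change from line to line and never depend on $N$. Let $\mathcal S$ be the set of translation invariant stationary measures on $\mathbb Z^d$. Given integers $M_N$ with $M_N/N^d\to\alpha$, let $\mu_N$ be the unique stationary measure on $\mathbb Z^d_N$ with $M_N$ particles.

**Theorem 2.1.** *There are measures $\nu_\alpha\in\mathcal S$, $\alpha\in[0,K]$, with $\nu_\alpha(\eta_0)=\alpha$ and the following properties.*

1. *Every element of $\mathcal S$ is a mixture of the $\nu_\alpha$, and $\mu_N\to\nu_\alpha$ weakly. For local functions $f,g$, we have $\operatorname{Cov}_{\nu_\alpha}(f,g\circ\tau_x)\to0$ as $|x|\to\infty$.*
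2. *For local $f$, the function $\tilde f(\alpha):=\nu_\alpha(f)$ is Lipschitz. Moreover $\Phi(\alpha):=\nu_\alpha(h(\eta_0))$ satisfies $\Phi'\ge h_*$ a.e.*
3. *Let $\bar r_i=\frac12\{r_i(\eta_0,\eta_{e_i})+r_i(\eta_{e_i},\eta_0)\}$ and $\sigma_i(\alpha):=\nu_\alpha(\bar r_i)$. Then $c\chi\le\sigma_i\le C\chi$.*

*Proof.* (a) Couple two copies $\eta,\xi$ so that each jump is made by both at the minimum of their two rates, and put $\zeta=\eta-\xi$. A jump of only one copy changes $\zeta$ into $\zeta-\delta_x+\delta_y$ for some neighbours $x,y$. By (A₁), this change is possible only if $\zeta_x>0$ or $\zeta_y<0$, so $|\zeta_x|+|\zeta_y|$ never increases. If $\zeta_x\ge0\ge\zeta_y$, then by (A₂) the change occurs at rate

$$h(\eta_x)-h(\xi_x)+h(\xi_y)-h(\eta_y)\ge h_*(\zeta_x-\zeta_y).\tag{2.1}$$

Hence, for a translation invariant initial law,

$$\frac d{dt}\mathbb E|\zeta_0(t)|\le-4h_*\sum_{|y|=1}\mathbb P\big(\zeta_0(t)>0>\zeta_y(t)\big).$$

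Let $\bar\mu$ be a translation invariant stationary law of the coupling. We claim that $\bar\mu(\zeta_x>0>\zeta_z)=0$ for all $x,z$. For neighbours this follows from the last inequality. We proceed by induction on $|x-z|_1$, and let $y$ be a neighbour of $x$ closer to $z$. On $\{\zeta_x>0>\zeta_z\}$ we have $\zeta_y=0$ a.s., so by (2.1) the process enters the null set $\{\zeta_y>0>\zeta_z\}$ at rate at least $h_*$. Stationarity proves the claim. Thus $\eta\le\xi$ or $\eta\ge\xi$, $\bar\mu$-a.s.

(b) Let $R(\eta)$ be the limit of the averages of $\eta$ over large cubes. It exists a.s. under a translation invariant law, and it is conserved by the dynamics. Therefore each $\mu\in\mathcal S$ is a mixture of its conditional laws given $R$, which belong to the sets $\mathcal S_\alpha:=\{\nu\in\mathcal S:R=\alpha\text{ a.s.}\}$.

Take $\nu\in\mathcal S_\alpha$ and $\nu'\in\mathcal S_{\alpha'}$ with $\alpha\le\alpha'$, and start the coupling from $\nu\otimes\nu'$. A limit point $\bar\mu$ of the time averaged laws is stationary and has marginals $\nu,\nu'$. By the ergodic theorem,

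$$\bar\mu(\zeta_0;\ \eta\ge\xi)=(\alpha-\alpha')\,\bar\mu(\eta\ge\xi)\le0.$$

Together with (a), this gives $\eta\le\xi$ a.s. and $\bar\mu(|\zeta_0|)=\alpha'-\alpha$. So $\mathcal S_\alpha$ has at most one element $\nu_\alpha$, and the bounds in (2) hold between any two densities for which $\nu_\alpha$ exists.

For $\alpha=\alpha'$, we also get $\mathbb E|\zeta_0(t)|\downarrow0$ as $t\to\infty$. Now

$$\big|\nu_\alpha(f\cdot g\circ\tau_x)-\mathbb E[f(\eta(t))g(\tau_x\xi(t))]\big|\le C_{f,g}\,\mathbb E|\zeta_0(t)|.$$

For fixed $t$, the expectation on the left tends to $\nu_\alpha(f)\nu_\alpha(g)$ as $|x|\to\infty$. Indeed, $\eta(0)$ and $\xi(0)$ are independent, and with probability tending to one the two factors use disjoint sets of Poisson clocks. This proves the decay of covariances.

(c) Let $p_s=e^{s\Delta}$, with convolution kernel $p_s(\cdot)$. We identify an array on $\mathbb Z_N^d$ with the step function on $\mathbb T^d$ taking its values on the cells $x/N+[0,1/N)^d$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mathbb T^d)$. For $0\le s<u$, put

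$$\Gamma=\int_s^up_t\,dt,\qquad F_{s,u}(\eta)=\sum_x\eta_x(\Gamma\eta)_x.$$

By symmetry, $\Gamma(0)-\Gamma(e_i)=\frac1{2d}\{p_s(0)-p_u(0)\}$. So a jump from $x$ to $y$ changes $F_{s,u}$ by

$$2\{(\Gamma\eta)_y-(\Gamma\eta)_x\}+\tfrac1d\{p_s(0)-p_u(0)\}.\tag{2.2}$$

Since $L\eta=\Delta h(\eta)$ and $\Delta\Gamma=p_u-p_s$, we obtain

$$N^{-d}LF_{s,u}\le-2\big\langle\eta,(p_s-p_u)h(\eta)\big\rangle+Cp_s(0).\tag{2.3}$$

Note that $\lim_{s\to\infty}\lim_{N\to\infty}p_s(0)=0$.

Integrating (2.3) against $\mu_N$ and letting $u\to\infty$ gives

$$\mu_N\big((\eta_0-M_NN^{-d})(p_sh(\eta))_0\big)\le Cp_s(0).$$

A limit point of $\mu_N$ lies in $\mathcal S$, so it has the form $\int\nu_{\alpha'}\,\vartheta(d\alpha')$, where $\vartheta$ has mean $\alpha$. Letting $N\to\infty$ and then $s\to\infty$, we deduce from (b) that

$$h_*\operatorname{Var}(\vartheta)\le\int(\alpha'-\alpha)\Phi(\alpha')\,\vartheta(d\alpha')\le0.$$

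Thus $\nu_\alpha$ exists for every $\alpha$, and $\mu_N\to\nu_\alpha$. This completes the proof of (1) and (2).

(d) The upper bound in (3) holds because $\sigma_i$ is Lipschitz and vanishes at $0$ and $K$. For the lower bound, let

$$q(z)=\tfrac12\big\{\operatorname{Cov}_{\nu_\alpha}(\eta_0,h(\eta_z))+\operatorname{Cov}_{\nu_\alpha}(\eta_z,h(\eta_0))\big\}.$$

The identity $\nu_\alpha(L(\eta_0\eta_z))=0$ reads

$$\Delta q=\sum_i\sigma_i(\alpha)\Delta_i\delta_0.\tag{2.4}$$

Average (2.4) over permutations of the coordinates. Since $q$ vanishes at infinity, the maximum principle gives $q(0)=\frac1d\sum_i\sigma_i(\alpha)$. Also $q(0)\ge h_*\operatorname{Var}_{\nu_\alpha}(\eta_0)$.

Let $B_i$ be the event that $(\eta_0,\eta_{e_i})$ is neither $(0,0)$ nor $(K,K)$. By (A₁), $\sigma_i(\alpha)$ is comparable to $\nu_\alpha(B_i)$. Therefore

$$\chi(\alpha)=\operatorname{Var}_{\nu_\alpha}(\eta_0)+\nu_\alpha\big(\eta_0(K-\eta_0)\big)\le C\max_l\nu_\alpha(B_l).$$

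From $B_l\setminus B_i$, a jump across the bond $\{0,e_l\}$ leads into $B_i$, at a rate bounded below. So $\nu_\alpha(L1_{B_i})=0$ implies $\nu_\alpha(B_l)\le C\nu_\alpha(B_i)$, and (3) follows. ∎

Fix $T>0$. Let $\mathbb P^N_\eta$ be the law on $[0,T]$ of the process on $\mathbb Z_N^d$ generated by $N^2L$ and started from $\eta$. Let $\rho^N_t$ be the step function of $\eta(t)$. For local $f$, let $f^N_t$ be the step function of $(f(\tau_x\eta(t)))_x$; in particular $h^N$ corresponds to $f=h(\eta_0)$. Finally, let $\kappa_\varepsilon$ be convolution with the heat kernel of $\mathbb T^d$ at time $\varepsilon^2$.

The next result takes the place of the superexponential one-block and two-block estimates.

**Theorem 2.2.** *Suppose that $\operatorname{Ent}(Q_N|\mathbb P^N_{\eta^N})=O(N^d)$ for some configurations $\eta^N$. Let $f$ be local, and let $G$ be bounded and measurable on $[0,T]\times\mathbb T^d$ and Lipschitz in $x$, uniformly in $t$. Then there is $C>0$ such that for all $\varepsilon\in(0,1)$,*

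$$\limsup_{N\to\infty}\mathbb E_{Q_N}\Big|\int_0^T\big\langle G_t,f^N_t-\tilde f(\kappa_\varepsilon\rho^N_t)\big\rangle\,dt\Big|\le C\sqrt\varepsilon.$$

*Proof.* (a) For any function $U$ of the configuration, the random variable

$$\exp\Big\{U(\eta(T))-U(\eta(0))-N^2\int_0^Te^{-U}Le^U(\eta(t))\,dt\Big\}$$

has mean one under $\mathbb P^N_{\eta^N}$. Suppose that $|U|\le CN^d$ and that each jump changes $U$ by at most $C/N$. Then $e^{-U}Le^U\le LU+CN^{d-2}$, and (1.3) yields

$$-\mathbb E_{Q_N}\int_0^TLU(\eta(t))\,dt\le CN^{d-2}.\tag{2.5}$$

(b) Let $\bar\mu_N$ be the law of $\tau_x\eta(t)$ under $Q_N$, averaged over $x$ and $t$. Fix $\varepsilon$, and pass to a subsequence along which the upper limit is attained and $\bar\mu_N\to\mu$. For local $g$, apply (2.5) to $U=\pm N^{-1}\sum_xg\circ\tau_x$. This gives $|\bar\mu_N(Lg)|\le C_g/N$, so that $\mu\in\mathcal S$.

By Theorem 2.1, $\mu$ is a mixture of the $\nu_\alpha$, and $\sum_xp_s(x)g\circ\tau_x\to\tilde g(\alpha)$ in $L^2(\nu_\alpha)$ as $s\to\infty$. Consequently

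$$\lim_{s\to\infty}\lim_{N\to\infty}\mathbb E_{Q_N}\int_0^T\big\|p_sg^N_t-\tilde g(p_s\rho^N_t)\big\|_{L^1}\,dt=0.\tag{2.6}$$

(c) Let $u=\varepsilon^2N^2$ with $N\ge1/\varepsilon$, and take $U=F_{2s,2s+u}/(\varepsilon N^2)$. Then $0\le U\le K^2N^d$. The standard bound $\sum_z|p_t(z+e_i)-p_t(z)|\le Ct^{-1/2}$ and (2.2) show that a jump changes $U$ by at most $C/N$, where $C$ is independent of $s$ and $\varepsilon$. Write $v=p_s\rho^N_t$. By (2.3) and (2.5),

$$\mathbb E_{Q_N}\int_0^T\big\langle v,(1-p_u)p_sh^N_t\big\rangle\,dt\le C\{\varepsilon+p_{2s}(0)\}.$$

By (2.6), we may replace $p_sh^N_t$ by $\Phi(v)$. Moreover, by Jensen's inequality,

$$\langle v,(1-p_u)\Phi(v)\rangle=\frac1{2N^d}\sum_{x,y}p_u(x-y)(v_x-v_y)\{\Phi(v_x)-\Phi(v_y)\}\ge\frac{h_*}2\|v-p_uv\|^2.$$

Hence

$$\limsup_{s\to\infty}\limsup_{N\to\infty}\mathbb E_{Q_N}\int_0^T\|v-p_uv\|^2\,dt\le C\varepsilon.\tag{2.7}$$

For fixed $s$, both $\langle G_t,f^N_t-p_sf^N_t\rangle$ and $\|p_uv-\kappa_\varepsilon\rho^N_t\|$ tend to zero as $N\to\infty$, uniformly in the configuration. The first does so by the regularity of $G$, and the second by the local central limit theorem. Since $\tilde f$ is Lipschitz, (2.6) and (2.7) finish the proof. ∎

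## 3 Large deviations of the density and current

### 3.1 The main result

From now on $\Delta$ is the Laplacian of $\mathbb T^d$. Let $\mathcal M$ be the set of measurable functions $\gamma:\mathbb T^d\to[0,K]$, with the weak topology. It is compact and metrizable. Let $\mathcal W$ be the space of $\mathbb R^d$-valued formal Fourier series, with the topology of convergence of each coefficient.

The empirical current $W^N_t\in\mathcal W$ is the step function whose $i$-th component, on the cell of $x$, is $N^{-1}$ times the net number of jumps from $x$ to $x+e_i$ up to time $t$. Conservation of particles reads

$$\rho^N_t-\rho^N_0=-\sum_iN\big\{W^N_{i,t}-W^N_{i,t}(\cdot-e_i/N)\big\}.\tag{3.1}$$

We regard $X^N=(\rho^N,W^N)$ as an element of the Skorokhod space $D([0,T];\mathcal M\times\mathcal W)$.

A *controlled path* on a time interval is a pair $(\rho,j)$ such that $t\mapsto\rho_t\in\mathcal M$ is continuous, $j$ is a vector field which is square integrable in $(t,x)$, and

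$$\partial_t\rho=\Delta\Phi(\rho)-\operatorname{div}j\tag{3.2}$$

in the sense of distributions. With the convention $0/0=0$, its action is

$$\mathcal A(\rho,j)=\frac14\sum_i\iint\frac{j_i^2}{\sigma_i(\rho)}\,dx\,dt.$$

To a controlled path on $[0,T]$ we associate $X=(\rho,W)$, where $W_t=\int_0^t\{j_s-\nabla\Phi(\rho_s)\}\,ds$. Set $I_\gamma(X)=\mathcal A(\rho,j)$ if $X$ arises in this way with $\rho_0=\gamma$, and $I_\gamma(X)=\infty$ otherwise. This is the functional (1.1).

**Theorem 3.1.** *Assume* (A₁) *and* (A₂), *and let the step functions of $\eta^N$ converge to $\gamma$ in $\mathcal M$. Then under $\mathbb P^N:=\mathbb P^N_{\eta^N}$, the sequence $X^N$ satisfies the large deviation principle with speed $N^d$ and good rate function $I_\gamma$.*

*Proof.* The level sets are compact by Lemma 3.2(3) below.

(a) *Exponential martingales.* Let $E$ be a smooth vector field on $[0,T]\times\mathbb T^d$, and let $E^N(t,x)$ be its average over the cell of $x$. Multiply the rate of the jump $x\to x+e_i$ by $e^{E^N_i(t,x)/N}$, and the rate of the reverse jump by $e^{-E_i^N(t,x)/N}$. Let $\mathbb P^{N,E}$ be the resulting law, and let $Z^E_t$ be its density process with respect to $\mathbb P^N$. Girsanov's formula for jump processes, Taylor's formula, (A₂) and a summation by parts give

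$$N^{-d}\log Z^E_t=\int_0^t\langle E_s,dW^N_s\rangle-\int_0^t\Big\{\langle h^N_s,\operatorname{div}E_s\rangle+\sum_i\langle\bar r^N_{i,s},E_{i,s}^2\rangle\Big\}ds+O(N^{-1}),\tag{3.3}$$

with a deterministic bound on the error.

(b) *Tightness.* Let $\operatorname{Ent}(Q_N|\mathbb P^N)=O(N^d)$. Fix a trigonometric polynomial vector field $G$, and take $\delta\in(0,1)$ and $b>0$. Apply Doob's inequality to $Z^E_t/Z^E_s$ with $E=\pm\delta^{-1/2}G$. For large $N$, (3.3) gives

$$\mathbb P^N\Big(\sup_{t\in[s,s+\delta]}|\langle W^N_t-W^N_s,G\rangle|>b\Big)\le2\exp\big\{-N^d(b\delta^{-1/2}-C_G)\big\}.$$

Sum over $s\in\delta\mathbb N$ and use the second inequality in (1.3). It follows that the modulus of continuity of $\langle W^N,G\rangle$ tends to zero in $Q_N$-probability, as $N\to\infty$ and then $\delta\to0$. By (3.1), the same holds for each Fourier coefficient of $\rho^N$. So $X^N$ is tight under $Q_N$. Every limit $X=(\rho,W)$ is continuous and satisfies $W_0=0$ and $\rho_t=\gamma-\operatorname{div}W_t$.

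For fixed $\varepsilon$, the map $\rho\mapsto\int_0^T\langle G_t,\tilde f(\kappa_\varepsilon\rho_t)\rangle dt$ is continuous. Thus Theorem 2.2 shows that, whenever $X^N\to X$ in law,

$$\int_0^T\langle G_t,f^N_t\rangle\,dt\longrightarrow\int_0^T\langle G_t,\tilde f(\rho_t)\rangle\,dt\tag{3.4}$$

in law, jointly with $X^N$ and for finitely many pairs $(f,G)$ as in that theorem.

(c) *Upper bound.* Let $\mathcal C$ be closed, and suppose that $-N^{-d}\log\mathbb P^N(X^N\in\mathcal C)\to a<\infty$ along a subsequence. Put $Q_N=\mathbb P^N(\,\cdot\mid X^N\in\mathcal C)$, so that $N^{-d}\operatorname{Ent}(Q_N|\mathbb P^N)\to a$. By (b), along a further subsequence $X^N$ converges in law to some $X$ with values in $\mathcal C$.

Consider fields $E$ which are polynomials in $t$ and trigonometric polynomials in $x$. By (3.3) and (3.4), $N^{-d}\log Z^E_T$ converges in law to

$$J_E(X)=\ell(E)-\sum_i\iint\sigma_i(\rho)E_i^2,$$

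where

$$\ell(E)=\langle W_T,E_T\rangle-\int_0^T\big\{\langle W_t,\partial_tE_t\rangle+\langle\Phi(\rho_t),\operatorname{div}E_t\rangle\big\}\,dt.$$

For finitely many such fields $E^1=0,E^2,\dots,E^k$, we have $\mathbb E_{\mathbb P^N}\max_lZ^{E^l}_T\le k$. So (1.3) and Fatou's lemma give $\mathbb E\max_lJ_{E^l}(X)\le a$. By monotone convergence along the fields with rational coefficients, $\mathbb E\sup_EJ_E(X)\le a$.

If the supremum is finite, the Riesz theorem provides $\bar E$ such that

$$\ell(E)=2\sum_i\iint\sigma_i(\rho)\bar E_iE_i,\qquad\sup_EJ_E(X)=\sum_i\iint\sigma_i(\rho)\bar E_i^2.$$

With $j_i=2\sigma_i(\rho)\bar E_i$, the first identity says that $W_t=\int_0^t\{j_s-\nabla\Phi(\rho_s)\}ds$, and the second that the supremum is $I_\gamma(X)$. Therefore $\inf_{\mathcal C}I_\gamma\le a$.

(d) *Lower bound.* Let $\mathcal O$ be open. By Lemma 3.3 below, for smooth $E$ the sequence $X^N$ converges under $\mathbb P^{N,E}$ to a path $X^{\gamma,E}$, and $N^{-d}\operatorname{Ent}(\mathbb P^{N,E}|\mathbb P^N)\to I_\gamma(X^{\gamma,E})$. If $X^{\gamma,E}\in\mathcal O$, then (1.3) gives

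$$\liminf_{N\to\infty}N^{-d}\log\mathbb P^N(X^N\in\mathcal O)\ge-I_\gamma(X^{\gamma,E}).$$

Lemma 3.4 below extends this bound to every $X\in\mathcal O$. ∎

### 3.2 The controlled equation

We know only that $\Phi$ is Lipschitz, and we rely on two facts about Sobolev functions. First, if $u\in H^1$, then $\nabla u=0$ a.e. on the preimage of any null set, and $\nabla\Phi(u)=\Phi'(u)\nabla u$. Second, by Marcus and Mizel [22], the map $u\mapsto\Phi(u)$ is continuous on $H^1$ for every Lipschitz function $\Phi$. By dominated convergence, it is then continuous on $L^2_tH^1_x$.

For $z$ of mean zero, write $\|z\|_{-1}^2=\langle z,(-\Delta)^{-1}z\rangle$. For $\gamma\in\mathcal M\cap H^1$, let

$$\mathcal E(\gamma)=\int_{\mathbb T^d}\frac{|\nabla\gamma|^2}{\chi(\gamma)}\,dx.$$

**Lemma 3.2.**

1. *A controlled path of finite action satisfies $\int\mathcal E(\rho_t)\,dt\le C\{1+\mathcal A(\rho,j)\}$, where $C$ does not depend on the time interval. If $f$ is continuous on $[0,K]$, $f'$ is locally Lipschitz on $(0,K)$ and $|f''|\le C/\chi$, then*
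$$\int f(\rho_t)\,dx-\int f(\rho_s)\,dx=\int_s^t\!\!\int f''(\rho)\,\nabla\rho\cdot\{j-\nabla\Phi(\rho)\}.\tag{3.5}$$
2. *Let $(\rho,j)$ and $(\rho',j')$ be controlled paths on a bounded interval with the same initial value. Suppose that $j_i=2\sigma_i(\rho)E_i$ and $j'_i=2\sigma_i(\rho')E'_i$, where $E\in L^2_tL^\infty_x$ and $E'\in L^2_{t,x}$. Then $\|\rho-\rho'\|_{L^2_{t,x}}\le C_E\|E-E'\|_{L^2_{t,x}}$.*
3. *On a bounded interval, every sequence of controlled paths with bounded action has a subsequence along which $\rho$ and $W$ converge uniformly in time. The limit is a controlled path, whose action is at most the lower limit of the actions.*

*Proof.* Let $z=\rho-\rho'$ be the difference of two controlled paths of the same mass. Summing (3.2) over Fourier modes and using $\Phi'\ge h_*$, we get

$$\frac d{dt}\|z\|_{-1}^2+2h_*\|z\|^2\le2\big\langle\nabla(-\Delta)^{-1}z,\ j-j'\big\rangle.\tag{3.6}$$

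(1) Take for $(\rho',j')$ the translate of $(\rho,j)$ by $y\in\mathbb R^d$. Then $\|z\|_{-1}\le K|y|$. Moving the translation onto the first factor shows that the right side of (3.6) is at most $2|y|\,\|z\|\,\|j\|$. So $\int\|z\|^2dt\le C|y|^2(1+\int\|j\|^2dt)$ for all $y$. Hence $\rho\in L^2_tH^1_x$ and $\partial_t\rho\in L^2_tH^{-1}_x$.

The usual chain rule now gives (3.5) for smooth $f$. It extends to bounded measurable $f''$ by bounded a.e. approximation and the first fact above. Choose $f''=1/(\chi+\delta)$ with $f(K/2)=f'(K/2)=0$, so that $f$ is bounded uniformly in $\delta$. Then (3.5), Theorem 2.1(3) and the Cauchy–Schwarz inequality give

$$\iint\frac{|\nabla\rho|^2}{\chi(\rho)+\delta}\le C\{1+\mathcal A(\rho,j)\}.$$

Let $\delta\to0$. The general case of (3.5) follows by truncating $f''$ and using dominated convergence.

(2) Since $\sigma_i$ is bounded and Lipschitz, $\|j_t-j'_t\|\le C\|E_t\|_\infty\|z_t\|+C\|E_t-E'_t\|$. So (3.6) implies

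$$\frac d{dt}\|z\|_{-1}^2+h_*\|z\|^2\le C(1+\|E_t\|_\infty^2)\|z\|_{-1}^2+C\|E_t-E'_t\|^2,$$

and Gronwall's lemma applies.

(3) The controls are bounded in $L^2_{t,x}$. By (1), the densities are bounded in $L^2_tH^1_x$, and their time derivatives in $L^2_tH^{-1}_x$. Along a subsequence, $j$ converges weakly and $\rho$ converges uniformly in $\mathcal M$. By interpolation, $\rho$ also converges strongly in $L^2_{t,x}$. So (3.2) and the formula for $W$ pass to the limit. Finally,

$$\mathcal A(\rho,j)=\sup_{E\text{ smooth}}\iint\Big\{j\cdot E-\sum_i\sigma_i(\rho)E_i^2\Big\}$$

is lower semicontinuous for this convergence. ∎

### 3.3 Approximation by smooth fields

**Lemma 3.3.** *For $\gamma\in\mathcal M$ and smooth $E$, there is a unique controlled path with $\rho_0=\gamma$ and $j_i=2\sigma_i(\rho)E_i$. Denote the associated pair by $X^{\gamma,E}=(\rho^{\gamma,E},W^{\gamma,E})$. In the setting of Theorem 3.1, $X^N\to X^{\gamma,E}$ in $\mathbb P^{N,E}$-probability, and $N^{-d}\operatorname{Ent}(\mathbb P^{N,E}|\mathbb P^N)\to I_\gamma(X^{\gamma,E})$. Moreover,*

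$$\|\rho^{\gamma,E}_t-\rho^{\gamma',E}_t\|_{L^1}\le\|\gamma-\gamma'\|_{L^1},\qquad\gamma,\gamma'\in\mathcal M.\tag{3.7}$$

*Proof.* Uniqueness follows from Lemma 3.2(2). Multiplying a jump rate by $e^\theta$ contributes to the entropy that rate times $\theta e^\theta-e^\theta+1=\theta^2/2+O(\theta^3)$. Hence

$$N^{-d}\operatorname{Ent}(\mathbb P^{N,E}|\mathbb P^N)=\mathbb E_{\mathbb P^{N,E}}\int_0^T\sum_i\langle\bar r^N_{i,t},E_{i,t}^2\rangle\,dt+O(N^{-1}).\tag{3.8}$$

This is bounded, so step (b) of the proof of Theorem 3.1 applies to $Q_N=\mathbb P^{N,E}$. For a trigonometric polynomial vector field $G$, the process

$$\langle W^N_t,G\rangle-\int_0^t\Big\{\langle h^N_s,\operatorname{div}G\rangle+2\sum_i\langle\bar r^N_{i,s},E_{i,s}G_i\rangle\Big\}ds$$

is, up to $O(N^{-1})$, a martingale of variance $O(N^{-d})$. By (3.4), every limit of $X^N$ is a controlled path with $j_i=2\sigma_i(\rho)E_i$. This proves existence and convergence, once $\gamma$ is approximated by configurations as below. The limit of the entropy follows from (3.8) and (3.4).

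Let $\gamma^N_x$ and $\gamma'^N_x$ be the cell averages of $\gamma$ and $\gamma'$, and let $U_x$ be independent and uniform on $[0,1)$. Put

$$\eta^N_x=\lfloor\gamma^N_x+U_x\rfloor,\qquad\xi^N_x=\lfloor\gamma'^N_x+U_x\rfloor.$$

By the law of large numbers, we can choose realizations which converge to $\gamma$ and $\gamma'$ in $\mathcal M$ and satisfy $\limsup_N\|\eta^N-\xi^N\|_{L^1}\le\|\gamma-\gamma'\|_{L^1}$. The factors $e^{\pm E^N_i/N}$ do not depend on the configuration. So, as in step (a) of the proof of Theorem 2.1, $\sum_x|\eta_x-\xi_x|$ does not increase under the coupling. Since the $L^1$ norm is weakly lower semicontinuous, (3.7) follows. ∎

**Lemma 3.4.** *If $I_\gamma(X)<\infty$, then there are smooth fields $E^n$ such that $X^{\gamma,E^n}\to X$ and $I_\gamma(X^{\gamma,E^n})\to I_\gamma(X)$.*

*Proof.* Let $(\rho,j)$ be the controlled path of $X$, and let $\lambda=\rho^{\gamma,0}$ be the uncontrolled solution. If $\int\gamma$ equals $0$ or $K$, then $X=X^{\gamma,0}$. Otherwise we make three successive approximations.

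(a) For small $t_0>0$, modify the path as follows. Follow $\lambda_t$ on $[0,t_0]$ with zero control. Return along $\lambda_{2t_0-t}$ on $[t_0,2t_0]$ with control $2\nabla\Phi(\lambda_{2t_0-t})$. Then follow $(\rho,j)_{t-2t_0}$. The first two pieces cost at most $C\int_0^{t_0}\mathcal E(\lambda_t)\,dt$, which tends to zero by Lemma 3.2(1). The modified density and current converge uniformly as $t_0\to0$. So we may assume that $j=0$ and $\rho=\lambda$ on some interval $[0,t_0]$.

(b) Both $\lambda$ and $K-\lambda$ are nonnegative weak solutions of $\partial_tu=\operatorname{div}(\Phi'(\lambda)\nabla u)$ with positive mass. The coefficient is measurable and lies between two positive constants. By Moser's parabolic Harnack inequality [24], both solutions are bounded away from zero on $[t_0,T]\times\mathbb T^d$. Put

$$\rho^\varepsilon=(1-\varepsilon)\rho+\varepsilon\lambda,\qquad j^\varepsilon=(1-\varepsilon)j+\nabla\Phi(\rho^\varepsilon)-(1-\varepsilon)\nabla\Phi(\rho)-\varepsilon\nabla\Phi(\lambda).$$

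This is a controlled path from $\gamma$, with $j^\varepsilon=0$ on $[0,t_0]$, and $j^\varepsilon\to j$ in $L^2_{t,x}$. By concavity, $\chi(\rho^\varepsilon)\ge(1-\varepsilon)\chi(\rho)+\varepsilon\chi(\lambda)$. Therefore

$$\frac{|j^\varepsilon|^2}{\chi(\rho^\varepsilon)}\le C\,\frac{|j|^2+|\nabla\rho|^2}{\chi(\rho)}+C\varepsilon\,\frac{|\nabla\lambda|^2}{\chi(\lambda)}.$$

The right side is integrable by Lemma 3.2(1). On $\{\chi(\rho)=0\}$ we have $j=\nabla\rho=0$ a.e., so there the left side tends to zero. Dominated convergence along a subsequence gives $\mathcal A(\rho^\varepsilon,j^\varepsilon)\to\mathcal A(\rho,j)$. So we may assume in addition that $\delta\le\rho\le K-\delta$ on $[t_0,T]$ for some $\delta>0$.

(c) Now $\bar E_i:=j_i/(2\sigma_i(\rho))$ belongs to $L^2([t_0,T]\times\mathbb T^d)$. On $[t_0,T]$ put

$$\rho^n=\kappa_{1/n}\rho,\qquad j^n=\kappa_{1/n}\{j-\nabla\Phi(\rho)\}+\nabla\Phi(\rho^n),\qquad\bar E^n_i=\frac{j^n_i}{2\sigma_i(\rho^n)}.$$

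Then $(\rho^n,j^n)$ is a controlled path, $\bar E^n\in L^2_tL^\infty_x$, and $\bar E^n\to\bar E$ in $L^2_{t,x}$.

By Lemma 3.2(2), we can choose $E^n\in C_c^\infty((t_0,T)\times\mathbb T^d)$ with two properties. It is within $1/n$ of $\bar E^n$ in $L^2_{t,x}$, and the solution with field $E^n$ started from $\rho^n_{t_0}$ at time $t_0$ is within $1/n$ of $\rho^n$ in $L^2_{t,x}$. The solution $u^n=\rho^{\gamma,E^n}$ equals $\rho$ on $[0,t_0]$, and $\rho^n_{t_0}\to\rho_{t_0}$ in $L^1$. So (3.7), applied from time $t_0$, gives $u^n\to\rho$ in $L^1_{t,x}$. The initial mismatch is not amplified, however large $E^n$ is.

It follows that $2\sigma_i(u^n)E^n_i\to j_i$ in $L^2_{t,x}$ and $\sum_i\iint\sigma_i(u^n)(E^n_i)^2\to\mathcal A(\rho,j)$. Each Fourier coefficient of the current, and hence of the density, then converges uniformly in time. ∎

## 4 Large deviations of the steady state

Fix $\alpha\in(0,K)$, and let $\mu_N$ be as in Section 2. For $\gamma\in\mathcal M$ with $\int\gamma=\alpha$, define the quasi-potential

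$$V(\gamma)=\inf\big\{\mathcal A(\rho,j):(\rho,j)\text{ is a controlled path on }(-\infty,0],\ \rho_0=\gamma\big\}.$$

Set $V=\infty$ on the rest of $\mathcal M$.

Consider such a path with finite action. By Lemma 3.2(1), there are times $t_n\to-\infty$ with $\mathcal E(\rho_{t_n})\to0$, and then $\rho_{t_n}\to\alpha$ in $L^2$ by the Poincaré inequality. So for $f$ as in Lemma 3.2(1) with $f(\alpha)=0$,

$$\int f(\gamma)\,dx=\int_{-\infty}^0\!\int f''(\rho)\,\nabla\rho\cdot\{j-\nabla\Phi(\rho)\}.\tag{4.1}$$

Taking $f(s)=(s-\alpha)^2$ and using the Poincaré inequality again, we get

$$\|\gamma-\alpha\|^2+\int_{-\infty}^0\|\rho_t-\alpha\|^2\,dt\le C\mathcal A(\rho,j).\tag{4.2}$$

**Theorem 4.1.** *Assume* (A₁) *and* (A₂). *Under $\mu_N$, the empirical density $\rho^N$ satisfies the large deviation principle in $\mathcal M$ with speed $N^d$ and good rate function $V$.*

*Proof.* By Lemma 3.2(3) and a diagonal argument, $V$ is lower semicontinuous on the compact space $\mathcal M$.

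(a) Let $\mathcal C$ be closed, and suppose that $-N^{-d}\log\mu_N(\rho^N\in\mathcal C)\to a<\infty$ along a subsequence. By stationarity, for each $T$ there are configurations $\eta^N$ with $M_N$ particles such that

$$\mu_N(\rho^N\in\mathcal C)\le\mathbb P^N_{\eta^N}(\rho^N_T\in\mathcal C).$$

Along a further subsequence, $\eta^N$ converges in $\mathcal M$. Theorem 3.1 then gives a controlled path on $[-T,0]$ with mass $\alpha$, endpoint in $\mathcal C$ and action at most $a+1/T$. Letting $T\to\infty$ and using Lemma 3.2(3), we obtain $\inf_{\mathcal C}V\le a$. In particular, by (4.2), $\rho^N\to\alpha$ in $\mu_N$-probability.

(b) Let $\mathcal O$ be open, and let $(\rho,j)$ be a path on $(-\infty,0]$ with mass $\alpha$, finite action and $\rho_0\in\mathcal O$. Write $z=\rho_{t_n}-\alpha$. We join the constant $\alpha$ to $\rho_{t_n}$ in unit time by the controlled path

$$u_t=\alpha+\{1-(1-t)^2\}z,\qquad j'_t=2(1-t)\nabla(-\Delta)^{-1}z+\nabla\Phi(u_t).$$

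By concavity, $\chi(u_t)\ge(1-t)^2\chi(\alpha)+\{1-(1-t)^2\}\chi(\rho_{t_n})$. So the action of this piece is at most $C\|z\|_{-1}^2+C\mathcal E(\rho_{t_n})$, which tends to zero. Thus for each $\varepsilon>0$ there is a controlled path on some $[0,T]$, from $\alpha$ to $\rho_0$, with action at most $\mathcal A(\rho,j)+\varepsilon$.

By (a), there are sets $\Lambda_N$ of configurations with $\mu_N(\Lambda_N)\ge1/2$, whose step functions converge to $\alpha$ uniformly. By stationarity,

$$\mu_N(\rho^N\in\mathcal O)\ge\tfrac12\min_{\eta\in\Lambda_N}\mathbb P^N_\eta(\rho^N_T\in\mathcal O).$$

Applying Theorem 3.1 to the minimizers proves the lower bound. ∎

We call $V$ *local* if there is a function $f$ such that $V(\gamma)=\int f(\gamma(x))\,dx$ for all $\gamma$ of mass $\alpha$. Let $\sigma^*=\max_i\sigma_i$ and $\sigma_*=\min_i\sigma_i$. When $\varsigma$ is one of $\sigma^*,\sigma_*,\sigma_i$, define

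$$\mathcal F_\varsigma(\gamma)=\int f_\varsigma(\gamma)\,dx,\qquad f_\varsigma''=\Phi'/\varsigma,\qquad f_\varsigma(\alpha)=f_\varsigma'(\alpha)=0.$$

**Theorem 4.2.** *Assume* (A₁) *and* (A₂).

1. *On profiles of mass $\alpha$, we have $\mathcal F_{\sigma^*}\le V\le\mathcal F_{\sigma_*}$. In particular, $V$ is local if $\sigma_1\equiv\dots\equiv\sigma_d$.*
2. *If $\sigma_l(\alpha)<\sigma_i(\alpha)=\sigma^*(\alpha)$, then there is $c>0$ such that for all small $a>0$,*
$$V(\alpha+a\cos2\pi x_l)-V(\alpha+a\cos2\pi x_i)\ge ca^2.$$
*In particular, $V$ is not local.*
3. *Let $\alpha$ be a Lebesgue point of $\Phi'$, which is the case for almost every $\alpha$, and for every $\alpha$ if $h$ is affine. Then for each real trigonometric polynomial $u$ of mean zero,*
$$\lim_{a\to0}\frac{V(\alpha+au)}{a^2}=\frac{\Phi'(\alpha)}2\sum_{k\in\mathbb Z^d\setminus\{0\}}\frac{|k|^2}{\sum_i\sigma_i(\alpha)k_i^2}\,|\hat u(k)|^2.\tag{4.3}$$

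The kernel in (4.3) is the inverse of the structure factor predicted in [16, 18].

*Proof.* (1) Take a path of finite action ending at $\gamma$, and put $g=j-2\nabla\Phi(\rho)$. By (4.1) with $f=f_{\sigma^*}$,

$$\mathcal R:=\mathcal A(\rho,j)-\mathcal F_{\sigma^*}(\gamma)=\iint\Big\{\frac{|g|^2}{4\sigma^*(\rho)}+\sum_i\frac{j_i^2}4\Big(\frac1{\sigma_i(\rho)}-\frac1{\sigma^*(\rho)}\Big)\Big\}\ge0.\tag{4.4}$$

This is the lower bound. For the upper bound, let $\lambda$ be the uncontrolled solution from $\gamma$, and take $\rho_t=\lambda_{-t}$ and $j=2\nabla\Phi(\rho)$. The action of this path is $\sum_i\iint|\partial_i\Phi(\rho)|^2/\sigma_i(\rho)$. It is finite by Lemma 3.2(1), and at most $\mathcal F_{\sigma_*}(\gamma)$ by (4.1). If $\gamma$ depends only on $x_i$, then by uniqueness so does $\lambda$, and the same argument gives

$$V(\gamma)\le\mathcal F_{\sigma_i}(\gamma).\tag{4.5}$$

(2) Choose $\delta>0$ such that $1/\sigma_l-1/\sigma^*\ge c$ on $[\alpha-\delta,\alpha+\delta]$. Let $0<a\le\delta$ and $\gamma_l=\alpha+a\cos2\pi x_l$. Take a path of finite action ending at $\gamma_l$, and put $\Omega=\{(t,x):|\rho-\alpha|\le\delta\}$. Since $2h_*|\partial_l\rho|\le|j_l|+|g_l|$, (4.4) gives

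$$\iint|g|^2+\iint_\Omega|\partial_l\rho|^2\le C\mathcal R.$$

Next apply (4.1) to the function $f$ which vanishes on $[\alpha-\delta,\alpha+\delta]$ and has $f''=1$ outside this interval. Since $f(\gamma_l)=0$, we get $\iint_{\Omega^c}\nabla\rho\cdot\{g+\nabla\Phi(\rho)\}=0$. Hence $h_*^2\iint_{\Omega^c}|\nabla\rho|^2\le\iint|g|^2$, and so $\iint|\partial_l\rho|^2\le C\mathcal R$.

The function $b(t)=\langle\rho_t,\cos2\pi x_l\rangle$ satisfies

$$|b(t)|\le\|\partial_l\rho_t\|,\qquad|b'(t)|\le C\big(\|g_t\|+\|\partial_l\rho_t\|\big),\qquad b(t_n)\to0.$$

Therefore $a^2/4=b(0)^2\le2\int|bb'|\,dt\le C\mathcal R$. This proves $V(\gamma_l)\ge\mathcal F_{\sigma^*}(\gamma_l)+ca^2$.

On the other hand, $|1/\sigma_i(s)-1/\sigma^*(s)|\le C|s-\alpha|$ near $\alpha$. So (4.5) gives $V(\gamma_i)\le\mathcal F_{\sigma^*}(\gamma_i)+Ca^3$ for $\gamma_i=\alpha+a\cos2\pi x_i$. Every local functional, including $\mathcal F_{\sigma^*}$, takes the same value at $\gamma_i$ and $\gamma_l$. The assertion follows.

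(3) Write $D=\Phi'(\alpha)$, and let $\mathcal Q$ be the right side of (4.3). For $t\le0$, define trigonometric polynomials $v_t$ and $H_t$ of mean zero by

$$\hat v_t(k)=e^{4\pi^2D|k|^2t}\,\hat u(k),\qquad\hat H_t(k)=\frac{D|k|^2}{\sum_i\sigma_i(\alpha)k_i^2}\,\hat v_t(k).$$

They satisfy

$$\partial_tv=D\Delta v-2\sum_i\sigma_i(\alpha)\partial_i^2H,\qquad\partial_tH=-D\Delta H,\qquad\sum_i\sigma_i(\alpha)\iint(\partial_iH)^2=\tfrac12\langle u,H_0\rangle=\mathcal Q.$$

For small $a$, the density $\rho=\alpha+av$ is a controlled path with control

$$j_i=a\big\{2\sigma_i(\alpha)\partial_iH+(\Phi'(\rho)-D)\partial_iv\big\}.$$

The image of the finite measure $|\nabla v|^2dx\,dt$ under $v$ is absolutely continuous and compactly supported. As $a\to0$, the bounded functions $s\mapsto\Phi'(\alpha+as)-D$ tend to zero in measure on bounded sets. Hence $\iint|\Phi'(\rho)-D|^2|\nabla v|^2\to0$, and $a^{-2}\mathcal A(\rho,j)\to\mathcal Q$.

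Conversely, consider paths ending at $\alpha+au$ with action $O(a^2)$. By (4.2), $\iint|\rho-\alpha|^2=O(a^2)$. Testing (3.2) with $H$ gives

$$\iint j\cdot\nabla H=a\langle u,H_0\rangle-\iint\big\{\Phi(\rho)-\Phi(\alpha)-D(\rho-\alpha)\big\}\Delta H.$$

For each $\varepsilon>0$, the expression in braces is bounded by $\varepsilon|\rho-\alpha|+C_\varepsilon|\rho-\alpha|^2$. So the last integral is $o(a)$. Since $\sigma_i$ is Lipschitz,

$$\mathcal A(\rho,j)\ge a\iint j\cdot\nabla H-a^2\sum_i\iint\sigma_i(\rho)(\partial_iH)^2=a^2\mathcal Q+o(a^2).\qquad∎$$

The mobilities $\sigma_i$ are not explicit, so the condition in Theorem 4.2(2) has to be checked indirectly. We do this for multi-temperature dynamics, in which the jumps in direction $i$ exchange the on-site energy $\eta_x^2$ with a heat bath at inverse temperature $\beta_i$.

**(B)** $K\ge2$, and there are a positive function $w$ and real numbers $\beta_i$ such that, with $w_i(n)=w(n)e^{-\beta_in^2}$,

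$$w_i(n)w_i(m)\,r_i(n,m)=w_i(n-1)w_i(m+1)\,r_i(m+1,n-1),\qquad n\ge1,\ m\le K-1.$$

**Corollary 4.3.** *Assume* (A₁), (A₂) *and* (B). *For every $\alpha\in(0,K)$, the rate function $V$ is local if and only if $\beta_1=\dots=\beta_d$.*

*Proof.* (a) By (A₂) and (B),

$$w_i(n)w_i(m)r_i(n,m)-w_i(n+1)w_i(m-1)r_i(n+1,m-1)=w_i(n)w_i(m)\{h(n)-h(m)\},$$

where the second term is absent if $n=K$ or $m=0$. Summing, we find

$$r_i(n,m)=\sum_{k=0}^{\min(K-n,\,m)}\frac{w_i(n+k)w_i(m-k)}{w_i(n)w_i(m)}\{h(n+k)-h(m-k)\}.\tag{4.6}$$

If the $\beta_i$ coincide, so do the $r_i$. By uniqueness, the measures in Theorem 2.1 are then invariant under permutations of the coordinates. So the $\sigma_i$ coincide, and $V$ is local by Theorem 4.2(1).

(b) Conversely, let $V$ be local. By Theorem 4.2(2), all $\sigma_i(\alpha)$ have the same value $\sigma$. Then (2.4) and the maximum principle give $q=\sigma\delta_0$. A jump from a site with $n$ particles to a site with $m$ particles changes $\sum_x\eta_x^2$ by $2(m-n+1)$. Using (A₂) and translation invariance, we obtain

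$$\nu_\alpha(L_i\eta_0^2)=4\sigma_i(\alpha)-4\{q(0)-q(e_i)\}=0,\qquad1\le i\le d.\tag{4.7}$$

That is, no heat is exchanged with any of the baths.

Let $A(\eta,\eta')$ be $\mu_N(\eta)$ times the rate of the transition $\eta\to\eta'$, and consider the entropy production

$$\Sigma_N=\sum_{\eta,\eta'}A(\eta,\eta')\log\frac{A(\eta,\eta')}{A(\eta',\eta)}\ \ge\ \sum_{\eta,\eta'}\frac{\{A(\eta,\eta')-A(\eta',\eta)\}^2}{A(\eta,\eta')+A(\eta',\eta)}.$$

By (B), the logarithm of the ratio of the forward and backward rates of a jump in direction $i$ is the increment of $\sum_x\log w_i(\eta_x)$. By stationarity, $\mu_N(L\log\mu_N)=\mu_N(L\log w(\eta_0))=0$. Therefore

$$N^{-d}\Sigma_N=-\sum_i\beta_i\,\mu_N(L_i\eta_0^2),$$

which tends to zero by (4.7) and Theorem 2.1(1). By translation invariance and the Cauchy–Schwarz inequality, for each pair of neighbours $x,y$,

$$\sum_\eta\big|A(\eta,\eta^{xy})-A(\eta^{xy},\eta)\big|\le C(N^{-d}\Sigma_N)^{1/2}\longrightarrow0.$$

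So the marginal of $\nu_\alpha$ on any cube $\Lambda$ satisfies detailed balance for the jumps inside $\Lambda$.

(c) Since $0<\alpha<K$, for large $\Lambda$ this marginal charges some particle number between $2$ and $K(|\Lambda|-4)$. By detailed balance and (A₁), it charges every configuration with that particle number. Let $i\ne l$. Choose such a configuration with two particles at a site $x$ and none at $x+e_i$, $x+e_i+e_l$ and $x+e_l$. Move one particle around this square, visiting the sites in this order and returning to $x$.

By detailed balance, the product of the ratios of forward and backward rates along this cycle is $1$. The energy $\sum_x\eta_x^2$ decreases by $2$ at the first jump, which is in direction $i$, and increases by $2$ at the last jump, which is in direction $l$. By (B), the product therefore equals $e^{2(\beta_i-\beta_l)}$. Hence $\beta_i=\beta_l$. ∎

The proof also shows that, for unequal temperatures, the $\sigma_i(\alpha)$ are not all equal. By (2.4), $\nu_\alpha$ is then not a product measure. We end with a family of models satisfying all the assumptions.

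**Example 4.1 (Multi-temperature partial exclusion).** Let $K\ge2$. Given a strictly increasing function $h$, a positive function $w$ and numbers $\beta_i$, define $r_i$ by (4.6). The quantity $w_i(n)w_i(m)\{h(n)-h(m)\}$ is antisymmetric in $(n,m)$, so its sum over each line $n+m=\text{const}$ vanishes. It follows that $r_i(0,m)=r_i(n,K)=0$, and that (A₂) and (B) hold.

For $h(n)=n$, $w(n)=\binom Kn$ and $\beta_i=0$, formula (4.6) gives the partial exclusion rates $r_i(n,m)=n(K-m)/K$. These are positive and strictly monotone in each variable on $\{1,\dots,K\}\times\{0,\dots,K-1\}$. So (A₁) holds for all $(h,w,\beta_1,\dots,\beta_d)$ in an open set containing this point.

For $K=2$, the rates (1.2) satisfy (A₂) with $(h(0),h(1),h(2))=(0,a,a+b)$. They satisfy (B) with $w=1$ and $\beta_i=\frac12\log\frac{a+b}{s_i}$, and they satisfy (A₁) exactly when $0<s_i\le\min(a,b)$. This proves the three assertions made in Section 1.

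## References

[1] F. J. Alexander, G. L. Eyink, Shape-dependent thermodynamics and nonlocal hydrodynamics in a non-Gibbsian steady state of a drift-diffusion system, *Phys. Rev. E* 57 (1998), R6229.

[2] C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada, Euler hydrodynamics of one-dimensional attractive particle systems, *Ann. Probab.* 34 (2006), 1339–1369.

[3] S. Banerjee, A. Budhiraja, M. Perlmutter, Large deviations from the hydrodynamic limit for a system with nearest neighbor interactions, arXiv:1803.09344.

[4] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, C. Landim, Large deviations of the empirical current in interacting particle systems, *Theory Probab. Appl.* 51 (2007), 2–27.

[5] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, C. Landim, Macroscopic fluctuation theory, *Rev. Mod. Phys.* 87 (2015), 593–636.

[6] L. Bertini, A. Faggionato, D. Gabrielli, Large deviation principles for nongradient weakly asymmetric stochastic lattice gases, *Ann. Appl. Probab.* 23 (2013), 1–65.

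[7] T. Bodineau, G. Giacomin, From dynamic to static large deviations in boundary driven exclusion particle systems, *Stochastic Process. Appl.* 110 (2004), 67–81.

[8] P. Cardaliaguet, N. Dirr, P. E. Souganidis, Scaling limits and stochastic homogenization for some nonlinear parabolic equations, *J. Differential Equations* 307 (2022), 389–443.

[9] C. Cocozza-Thivent, Processus des misanthropes, *Z. Wahrsch. Verw. Gebiete* 70 (1985), 509–523.

[10] F. De Luca, M. E. Cates, C. Nardini, Generic nonlocal statistics of the stationary measure in conserved active systems, arXiv:2606.14483.

[11] B. Derrida, J. L. Lebowitz, E. R. Speer, Large deviation of the density profile in the steady state of the open symmetric simple exclusion process, *J. Stat. Phys.* 107 (2002), 599–634.

[12] G. L. Eyink, J. L. Lebowitz, H. Spohn, Hydrodynamics and fluctuations outside of local equilibrium: driven diffusive systems, *J. Stat. Phys.* 83 (1996), 385–472.

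[13] J. Farfan, C. Landim, M. Mourragui, Hydrostatics and dynamical large deviations of boundary driven gradient symmetric exclusion processes, *Stochastic Process. Appl.* 121 (2011), 725–758.

[14] B. Fehrman, B. Gess, Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift, *Invent. Math.* 234 (2023), 573–636.

[15] T. Funaki, H. Spohn, Motion by mean curvature from the Ginzburg–Landau ∇φ interface model, *Comm. Math. Phys.* 185 (1997), 1–36.

[16] P. L. Garrido, J. L. Lebowitz, C. Maes, H. Spohn, Long-range correlations for conservative dynamics, *Phys. Rev. A* 42 (1990), 1954–1968.

[17] T. Gobron, E. Saada, Couplings, attractiveness and hydrodynamics for conservative particle systems, *Ann. Inst. Henri Poincaré Probab. Stat.* 46 (2010), 1132–1177.

[18] G. Grinstein, D.-H. Lee, S. Sachdev, Conservation laws, anisotropy, and "self-organized criticality" in noisy nonequilibrium systems, *Phys. Rev. Lett.* 64 (1990), 1927–1930.

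[19] D. Heydecker, Pathological large deviations of the KMP process in dimension d ≥ 2, arXiv:2605.26652.

[20] C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, *Comm. Pure Appl. Math.* 42 (1989), 115–137.

[21] T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.

[22] M. Marcus, V. J. Mizel, Every superposition operator mapping one Sobolev space into another is continuous, *J. Funct. Anal.* 33 (1979), 217–229.

[23] M. Mariani, A Γ-convergence approach to large deviations, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* 18 (2018), 951–976.

[24] J. Moser, A Harnack inequality for parabolic differential equations, *Comm. Pure Appl. Math.* 17 (1964), 101–134.

[25] J. Quastel, Large deviations from a hydrodynamic scaling limit for a nongradient system, *Ann. Probab.* 23 (1995), 724–742.

[26] S. R. S. Varadhan, Scaling limits for interacting diffusions, *Comm. Math. Phys.* 135 (1991), 313–353.
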